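# The minimum bisection ratio converges: limits of sparse random graphs without convexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the minimum bisection of a random $d$-regular graph, or of $G(n,c/n)$, divided by $n$, converges almost surely to a constant. More generally, the free energy of every finite-spin model defined by a continuous function of local statistics converges on these graphs, with no convexity or sign assumption. Hence both random graphs converge in the local-global sense and are right-convergent for all positive weights. The proof rewires one large random graph into many small ones while keeping a Gibbs sample fixed.

## 1. Introduction

Throughout, $G_n$ is either $G(n,c/n)$ with $c>0$ fixed, or a uniformly random simple $d$-regular graph with $d\ge3$ fixed and $dn$ even. Almost sure statements hold for every coupling of the graphs $G_n$. The bisection width $\mathrm{bw}(G)$ is the least number of edges leaving a set of $\lfloor n/2\rfloor$ vertices.

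### Previous results

For $d=3$, Lichev and Mitsche [LM] proved that $0.103295\le \mathrm{bw}(G_n)/n\le 0.139822$ with high probability. Dembo, Montanari and Sen [DMS] determined the ratio up to $o(\sqrt d)$ for large $d$. It was not known whether the ratio has a limit for any fixed $d\ge3$. The same question for $G(n,c/n)$ is listed as open in [G2, §4].

The general question is whether sparse random graphs converge in a sense that sees global structure. It was posed by Bollobás and Riordan [BR] and by Hatami, Lovász and Szegedy [HLS]. Borgs, Chayes and Gamarnik [BCG, §6.2] describe it as perhaps the most important outstanding conjecture on sparse graph limits.

The main tool for proving that such limits exist has been interpolation [GT, FL]. Bayati, Gamarnik and Tetali [BGT] used it for independent sets and maximum cuts, Gamarnik [G1] and Salez [S] for classes of models satisfying a convexity condition, and Huang [H] for maximum bisection. The Mézard–Parisi formula was recently proved for diluted models that admit an interpolation upper bound [O, P1, P2]. For arbitrary interactions, [P2] gives a lower bound. Convexity has been removed for fully connected Gaussian spin glasses (see [CHI] and its references). Minimum bisection on sparse graphs is covered by none of these results.

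### New results

A *local observable* is a map $\Theta$ from isomorphism classes of rooted $q$-coloured balls of radius $r$ to a finite set. For a graph $G$ on $[n]$ and $\sigma\in[q]^n$, let $\mu^\Theta(G,\sigma)$ be the law of $\Theta$ at a uniformly random root. For a real function $\Gamma$ of this law, put
$$\Phi(G)=\frac1n\log\sum_{\sigma\in[q]^n}\exp\big(n\,\Gamma(\mu^\Theta(G,\sigma))\big).$$

**Theorem 1.** For every local observable $\Theta$ and every continuous $\Gamma$, the sequence $\Phi(G_n)$ converges almost surely to a constant.

**Corollary 2.**

1. $\mathrm{bw}(G_n)/n$ converges almost surely to a constant.
2. $G_n$ converges locally-globally. That is, for all $q,r$, the set of laws of coloured $r$-balls realized by $q$-colourings of $G_n$ converges almost surely to a deterministic set, in the Hausdorff metric induced by total variation.
3. For all positive vertex weights $a$ and positive symmetric edge weights $A$, the quantity $\frac1n\log\sum_\sigma\prod_v a(\sigma_v)\prod_{uv\in E(G_n)}A(\sigma_u,\sigma_v)$ converges almost surely to a constant.
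4. The Cheeger constant of the random $d$-regular graph converges in probability to a constant.

The proof does not identify the limits. In particular, the Zdeborová–Boettcher conjecture [ZB] becomes an identity between two constants that are now both known to exist, but we do not settle it.

Theorem 1 follows from a theorem on random factor graphs. Fix $q\ge 1$, $\ell\ge2$, $c>0$, a finite set $T$, a function $J:([q]\times T)^\ell\to\mathbb R$, and a Lipschitz function $\Gamma$ on the probability vectors on $[q]$. A *site* is an element of $[n]\times T$. A colouring $\sigma\in[q]^n$ has empirical law $p_\sigma$, and gives the site $(v,\tau)$ the label $(\sigma_v,\tau)$. Labellings are applied to tuples coordinatewise. Let $e_1,\dots,e_{\lfloor cn\rfloor}$ be independent uniform $\ell$-tuples of sites, called *edges*, and set
$$Z_n=\sum_{\sigma\in[q]^n}\exp\Big(n\Gamma(p_\sigma)-\sum_xJ(\sigma(e_x))\Big),\qquad F_n=\frac1n\mathbb E\log Z_n .$$

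**Theorem 3.** $F_n$ converges.

### Idea of the proof

Take a system of size $N\gg n$ with a Gibbs sample $\sigma$, and split its vertices at random into blocks of size $n$. We replace its edges, batch by batch, by edges inside blocks, never changing $\sigma$. The new edges must suit $\sigma$, yet look almost uniform to an observer who does not know $\sigma$. A potential built from relative entropies measures both requirements.

The new edges are chosen using $\sigma$ and samples from the observer's posterior marginals. Section 3 shows that such labels have the same statistics in almost all blocks, which is what replaces convexity. Section 4 uses online gradient descent to find a batch that barely increases the potential. At the end, the blocks are close to independent random systems of size $n$, and $\sigma$ witnesses $F_n\ge F_N-o(1)$.

## 2. Set-up and a pinning lemma

Adding a constant to $J$, we assume $J\ge0$. Coupling the edges shows that $F_n-F_{n'}\to0$ when $n'/n\to1$. So we can choose $N=N(n)=Mn$, with $M$ even, such that $F_{N}\to\limsup_n F_n$. It suffices to prove
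$$\liminf_{n\to\infty}(F_n-F_N)\ge0.\tag{1}$$

In Sections 2–5 all objects depend on $n$, while constants do not. A quantity is *negligible* if it is $O(Nn^{-a})$ for some constant $a>0$. We write $H$, $I$ and $\mathrm{KL}$ for entropy, mutual information and relative entropy.

Let $U=[N]\times T$ and $m=\lfloor cN\rfloor$. Let $e_1,\dots,e_m$ be the edges of the system of size $N$, called *old edges*, and let $\sigma$ be a sample from its Gibbs measure. Independently, let $\beta:[N]\to[M]$ be uniform among maps whose fibres, the *blocks*, all have size $n$. A site belongs to the block of its vertex.

Let $\nu$ be the uniform law on $U^\ell$, and $\nu_\beta$ the uniform law on tuples contained in a single block. Write $\langle\cdot\rangle$ and $\langle\cdot\rangle_\beta$ for the corresponding averages. Under $\nu_\beta$, each coordinate is uniform on $U$.

We need a variant of the pinning lemma of [Mo, RT, CKPZ]. Let $y:U\to[k]$ be random, and let $V$ be a random variable that determines $\beta$. Let $u_1,u_2,\dots$ be independent uniform sites, independent of $(V,y)$. Put
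$$P_j=(u_i,y(u_i))_{i\le j},\qquad h(j)=H\big(y(u_{j+1})\mid u_{j+1},V,P_j\big).$$
The function $h$ is nonincreasing, with values in $[0,\log k]$.

**Lemma 4.** Let $A$ be any random variable jointly distributed with $(V,y,P_j)$, and let $\iota=I(y;A\mid V,P_j)$. Let $\mu_u$ be the law of $y(u)$ given $(V,P_j)$. Let $\mu^A_u$ and $\mu_f^A$ be the laws of $y(u)$ and $y(f)$, for $f\in U^\ell$, given $(V,P_j,A)$. For every integer $r\ge1$,
$$\mathbb E\operatorname{avg}_u\mathrm{KL}(\mu_u^A\|\mu_u)\le h(j)-h(j+r)+\frac{\iota}{r},\tag{2}$$
$$\mathbb E\Big\langle \mathrm{KL}\Big(\mu_f^A\,\Big\|\bigotimes_{u\in f}\mu_u\Big)\Big\rangle_\beta\le \ell\big(h(j)-h(j+\ell r)\big)+\frac\iota r+O\big(\sqrt{M/r}\,\log k\big).\tag{3}$$

*Proof.* Given $\beta$, draw fresh independent tuples $\mathbf f=(f_1,\dots,f_r)$ from $\nu_\beta$. The left side of (3) equals $\ell h(j)-H(y(f_1)\mid f_1,V,P_j,A)$. By subadditivity,
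$$rH(y(f_1)\mid f_1,V,P_j,A)\ge H(y(\mathbf f)\mid \mathbf f,V,P_j,A)\ge H(y(\mathbf f)\mid \mathbf f,V,P_j)-\iota .$$

Compare the $\ell r$ sites of $\mathbf f$ with $\ell r$ independent uniform sites. In both samples, the number of sites in a given block has mean $\ell r/M$ and variance $O(r/M)$. Given these numbers, the sites are independent and uniform in their blocks. So the two multisets can be coupled, using only $\beta$, to differ in $O(\sqrt{rM})$ elements on average. By the chain rule,
$$H(y(\mathbf f)\mid \mathbf f,V,P_j)\ge \ell r\,h(j+\ell r)-O(\sqrt{rM}\log k).$$
This proves (3). The same argument with single sites needs no coupling and gives (2). ∎

## 3. The blocks stay alike

A *construction* starts from $(\sigma,e_1,\dots,e_m,\beta)$ and applies a bounded number of the three operations below. A *labelling* of the construction is a function on $U$ whose components are $\sigma$ and some of the posterior samples made so far.

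- **Auxiliary randomness.** Add a finite-valued random variable independent of everything so far.
- **Proposals.** Take a labelling $y$ and a deterministic function $\rho$ from $\ell$-tuples of labels to $[0,1]$. Draw a deterministic number, at most $O(N)$, of independent tuples $f$ from $\nu_\beta$. Independently give each an *acceptance bit*, equal to 1 with probability $\rho(y(f))$.
- **Posterior samples.** Take a labelling $y$, a constant $K$, and a deterministic integer $j_0\asymp N$. Let $V$ consist of $\beta$, all proposals and bits so far, and some function of the old edges and auxiliary variables. Choose $j$ uniformly in $[j_0,2j_0)$, choose fresh uniform sites $u_1,\dots,u_j$, and put $P=(j,P_j)$. Let $\mu_u$ be the law of $y(u)$ given $(V,P)$. Draw $a^1(u),\dots,a^K(u)$ from $\mu_u$, independently for all indices and all $u\in U$.

**Proposition 5.** For every labelling $y$ of a construction and every bounded function $\psi$ of $\ell$ labels,
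$$\mathbb E\,\big|\langle\psi(y(\cdot))\rangle_\beta-\langle\psi(y(\cdot))\rangle\big|\to0 .$$

*Proof.* **Step 1: coding.** Let $\Pi$ be a uniform partition of $[M]$ into pairs, independent of the whole construction. At each stage, split the data into a *base* $B$ and a string $X$.

The base contains $\sigma$, the old edges, the auxiliary variables, the first site of each proposal, and the numbers and locations of all pins. It also contains $\Pi$ and, for each vertex $v$, the pair containing $\beta(v)$.

The string $X$ has three kinds of coordinates:

- for each vertex $v$, a bit saying which member of its pair is $\beta(v)$;
- for each proposal, its acceptance bit and its remaining sites, each coded by its rank among the $2n|T|$ sites of the relevant pair of blocks;
- the posterior samples.

Thus $X$ has $O(N)$ coordinates, each with $n^{O(1)}$ possible values, and $(B,X)$ determines all the data.

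A *close twin* of $X$ is a string $X'$, on an extension of the probability space, such that $(B,X')$ has the law of $(B,X)$ and the expected Hamming distance $\mathbb E\,d(X,X')$ is negligible. Call $X$ *concentrated* if, whenever $I(W;X\mid B)$ is negligible, there is a close twin that is conditionally independent of $W$ given $B$. This is a quantitative form of extremality in Ornstein theory; see [Au]. We prove by induction over the operations that $X$ is concentrated.

**Step 2: transport.** If $Q$ is a product measure on $O(N)$ coordinates, any $Q'$ can be coupled with $Q$ at expected Hamming distance
$$O\Big(\sqrt{N\,\mathrm{KL}(Q'\|Q)}\Big).\tag{4}$$
This is Marton's inequality [Ma]. It also holds when $Q$ is uniform on the bit strings that split each pair of blocks evenly. Indeed, Azuma's inequality shows that 1-Lipschitz functions are then subgaussian with variance proxy $O(N)$, which implies (4) by [BG]. Applying this to the law of $X$ given $(B,W)$ shows that the initial string is concentrated.

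Adding to $B$ a variable $\xi$ independent of $(B,X)$ preserves concentration: apply the definition to $(W,\xi)$. This covers auxiliary variables, first sites of proposals, and pin numbers and locations.

Next, suppose $X$ is concentrated, and append $O(N)$ coordinates $Y_i$ that are conditionally independent with laws $\kappa_i(B,X)$. We claim that $(X,Y)$ is concentrated provided that
$$\mathbb E\sum_i\|\kappa_i(B,X)-\kappa_i(B,X')\|_{\rm TV}\ \text{ is negligible for every close twin }X'.\tag{5}$$

Suppose $I(W;X,Y\mid B)$ is negligible. Then so are $I(W;X\mid B)$ and $I(W;Y\mid B,X)$. Take a close twin $X'$ independent of $W$ given $B$, and realize it independently of $Y$ given $(B,X,W)$. Conditionally on $(B,X,W,X')$, couple $Y$ optimally with a string $Y'$ of law $\bigotimes_i\kappa_i(B,X')$. By (4), (5) and the triangle inequality, $\mathbb E\,d(Y,Y')$ is negligible. So $(X',Y')$ is the required twin. It remains to check (5).

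**Step 3: proposals.** Let $\tau_u\le1$ be the total variation distance in (5) for a proposal with first site $u$. Suppose that $X$ and $X'$ agree on the block and labels of $u$. Then $\tau_u$ is at most $O(1/n)$ times the number of disagreements in the pair of blocks containing $u$. Hence $\sum_u\tau_u=O(d(X,X'))$.

If $n_u$ proposals start at $u$, then $\mathbb E\sum_un_u^2=O(N)$. By Cauchy–Schwarz, $\mathbb E\sum_un_u\tau_u$ is negligible.

**Step 4: posterior samples.** Use primes for objects computed from $(B,X')$. Let $A$ consist of $\Pi$ and the list of coordinates where $X'$ differs from $X$, with their values in $X'$. Then $(V,P,A)$ determines $(V',P')$, and hence every $\mu'_u$.

If $p$ is the expected fraction of differing coordinates, the list has entropy $O(N)\,(p\log(e/p)+p\log n)$, which is negligible. Since $\Pi$ is independent of $(y,V,P)$, the information $\iota=I(y;A\mid V,P)$ is negligible.

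Apply (2) for each value of $j$, with $r=\lceil\sqrt{N(\iota+1)}\rceil$, and average over $j$. The average of $h(j)-h(j+r)$ is at most $r\log k/j_0$. So Pinsker's inequality shows that
$$\mathbb E\sum_u|\mu_u^A-\mu_u|^2\quad\text{is negligible},\tag{6}$$
where $|\cdot|$ is the Euclidean norm.

Let $\mathbf 1_{y(u)}$ be the indicator vector of $y(u)$. Since $X'$ is a close twin, up to a negligible error
$$\mathbb E\sum_u|\mathbf 1_{y(u)}-\mu'_u|^2\approx\mathbb E\sum_u|\mathbf 1_{y'(u)}-\mu'_u|^2=\mathbb E\sum_u|\mathbf 1_{y(u)}-\mu_u|^2 .$$
Now $\mu_u^A=\mathbb E[\mathbf 1_{y(u)}\mid V,P,A]$, and both $\mu_u$ and $\mu_u'$ are functions of $(V,P,A)$. By Pythagoras' theorem, the last display gives
$$\mathbb E\sum_u|\mu_u^A-\mu'_u|^2\approx\mathbb E\sum_u|\mu_u^A-\mu_u|^2 .$$
With (6), this shows that $\mathbb E\sum_u|\mu_u-\mu_u'|^2$ is negligible. Cauchy–Schwarz gives (5). The final string $X$ is therefore concentrated.

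**Step 5: symmetry.** Fix a label, and let $n_i$ be the number of sites in block $i$ carrying it. For each pair $\pi=\{i<i'\}$ of $\Pi$, let $\Delta_\pi(X)=n_i-n_{i'}$. All operations commute with renaming the blocks, and swapping the names $i,i'$ leaves $B$ unchanged. Thus $\mathbb E[\Delta_\pi\mid B]=0$.

Let $W_\pi$ be the sign of $\Delta_\pi(X)$. The information $I(W;X\mid B)=O(N/n)$ is negligible. Take a close twin $X'$ independent of $W$ given $B$. Then
$$\mathbb E\sum_\pi|\Delta_\pi(X)|=\mathbb E\sum_\pi W_\pi\big(\Delta_\pi(X)-\Delta_\pi(X')\big)=O\big(\mathbb E\,d(X,X')\big)=o(N).$$
As $\Pi$ is uniform and independent of the counts, it follows that $\mathbb E\sum_i|n_i-\bar n|=o(N)$, where $\bar n$ is their average. So the empirical law of $y$ in a uniformly random block is within $o(1)$, in expectation, of its empirical law on $U$. Taking $\ell$-fold products proves the proposition. ∎

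## 4. Exchanging a batch of edges

Fix $\gamma,\lambda,\eta\in(0,1)$ with $\gamma<c/3$, and put $t=\lfloor\gamma N\rfloor$. A constant $\alpha\in(0,1)$ will be chosen below.

Under the *reference law*, given $\beta$, old edges have law $\nu$, proposals have law $\nu_\beta$, and acceptance bits are Bernoulli$(\alpha)$, all independently. For a list $A$ of such objects and a variable $V$ determining $\beta$, put
$$D(A\mid V)=\mathbb E\,\mathrm{KL}\big(\mathrm{law}(A\mid V)\,\|\,\text{reference law}\big).$$
We have
$$D(A,A'\mid V)=D(A\mid V)+D(A'\mid V,A),\qquad D(A\mid V,V')=D(A\mid V)+I(A;V'\mid V).\tag{7}$$
If $A$ consists of $b$ old edges and $\psi:U^\ell\to\mathbb R$ is determined by $V$, the variational formula for relative entropy and $\log x\le x-1$ give
$$D(A\mid V)\ge\mathbb E\Big[\sum_{e\in A}\psi(e)+b\,\langle1-\exp\psi\rangle\Big].\tag{8}$$

A *state* is a construction together with a deterministic integer $s\in[2t,m]$, subject to one condition. Writing $\mathcal N$ for the list of all proposals and bits, the law of $(\sigma,\beta,\mathcal N,e_1,\dots,e_s)$ must be invariant under permutations of $e_1,\dots,e_s$. Define
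$$D_{\rm vis}(x)=D(\mathcal N,e_{\le x}\mid\beta),\qquad D_{\rm hid}(x)=D(\mathcal N,e_{\le x}\mid\beta,\sigma),$$
$$\mathcal E=\mathbb E\Big[\sum_{x\le s}J(\sigma(e_x))+\sum_{f\text{ accepted}}J(\sigma(f))\Big].$$
Both $D_{\rm vis}$ and $D_{\rm hid}$ are nonnegative and nondecreasing. The *potential* of the state is
$$\Psi=\frac1t\sum_{s-2t<x\le s-t}D_{\rm vis}(x)+\lambda\big(D_{\rm hid}(s)+\mathcal E\big).$$

**Proposition 6.** There are constants $\alpha,\theta>0$, depending only on the model and on $\gamma,\lambda,\eta$, with the following property. Every state with $s\ge3t$ extends, for large $n$, to a state with $s-b$ old edges and $b/\alpha$ additional proposals, where $\theta N\le b\le t$, whose potential is at most $\Psi+\eta b$.

We will construct $R$ candidate extensions and show that one of them works.

### 4.1. Gradient descent and constants

Put $\varepsilon=\eta/10$ and $\varphi(w)=w\log w-w+1$. For small $\delta>0$, let $\Lambda=\delta^{-1/\lambda}$. Consider numbers
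$$g\in[\log\delta,\ \log\Lambda+\lambda\|J\|_\infty].\tag{9}$$
The minimum of $wg+\lambda\varphi(w)$ over $w>0$ is $\lambda(1-e^{-g/\lambda})$, attained at $e^{-g/\lambda}\le\Lambda$. Restricting $w$ to $[\delta,\Lambda]$ raises the minimum by at most $\delta(\lambda+\log\Lambda+\lambda\|J\|_\infty)$. Fix $\delta$ so that this is at most $\varepsilon$.

Given any $g_1,\dots,g_R$ in the range (9), with mean $\bar g$, define $w_1=1$ and
$$w_{i+1}=\text{the point of }[\delta,\Lambda]\text{ nearest to }w_i-R^{-1/2}d_i,\qquad d_i=g_i+\lambda\log w_i.\tag{10}$$
This is Zinkevich's online gradient descent [Z]. We use it much as boosting is used in [TTV]. For every $w\in[\delta,\Lambda]$,
$$(w_{i+1}-w)^2\le(w_i-w)^2-2R^{-1/2}d_i(w_i-w)+d_i^2/R .$$
Sum over $i$ and use the convexity of $\varphi$. For a sufficiently large constant $R$, we obtain
$$\frac1R\sum_{i=1}^R\big(w_ig_i+\lambda\varphi(w_i)\big)\le\lambda(1-e^{-\bar g/\lambda})+2\varepsilon.\tag{11}$$

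Uniformly for $w\in[\delta,\Lambda]$, we have $\mathrm{KL}(\mathrm{Ber}(\alpha w)\|\mathrm{Ber}(\alpha))=\alpha\varphi(w)+O(\alpha^2)$. Choose $\alpha<1/\Lambda$, with $1/\alpha$ an integer, so that
$$\mathrm{KL}(\mathrm{Ber}(\alpha w)\|\mathrm{Ber}(\alpha))\le\alpha(\varphi(w)+\varepsilon)\quad\text{on }[\delta,\Lambda].\tag{12}$$

Let $C_0$ bound $\Lambda/\delta+1$, all values $|g|+1$ in (9), and $\varphi+1$ on $[\delta,\Lambda]$. Choose $K$ and $\varepsilon'>0$ with
$$C_0\Lambda\big(\sqrt{(\ell+1)\varepsilon'}+K^{-1/2}\big)\le\varepsilon.\tag{13}$$
Put $k=(q|T|+1)^{(K+1)^R}$, which bounds all label alphabets below. Choose integers $Q_1\ge2\log k/\varepsilon$ and $Q_2\ge C_0/\varepsilon'$, and put $Q=2+\ell Q_1Q_2$. The constant $\theta$ is chosen last, sufficiently small in terms of all the others.

### 4.2. The candidates

We perform $R$ rounds, starting from the labelling $y_1=\sigma$. At the start of round $i$ we have a labelling $y_i$ and a weight $w_i:U^\ell\to[\delta,\Lambda]$ of the form $w_i(f)=\omega_i(y_i(f))$, where $\omega_i$ is deterministic. Initially $w_1=1$.

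Draw an auxiliary uniform permutation $\pi_i$ of $[s]$ and a uniform integer $s_i\in(s-2t,s-t]$. Put
$$V_i=(\beta,\mathcal N,s_i,e_{\pi_i(1)},\dots,e_{\pi_i(s_i)}).$$
Let $h$ be the function of Section 2 for $(y_i,V_i)$. Since $h$ is monotone and bounded by $\log k$, one of the numbers $j_0=Q^a\lceil\theta N\rceil$, for integers $0\le a\le\log k/\varepsilon'$, satisfies
$$h(j_0)-h(Qj_0)\le\varepsilon'.\tag{14}$$
Put $b_i=Q_1j_0$. Both $j_0$ and $b_i$ are $O(\theta N)$, with a constant independent of $\theta$ and of the state.

Make posterior samples $a_i^1,\dots,a_i^K$ of $y_i$, using $V_i$ and $j_0$. Define
$$\widehat w_i(f)=\frac1K\sum_{p=1}^K\omega_i(a_i^p(f)),\qquad g_i(f)=\log\widehat w_i(f)+\lambda J(\sigma(f)).$$
Let $y_{i+1}=(y_i,a_i^1,\dots,a_i^K)$, and define $w_{i+1}$ pointwise by (10). Then (11) holds at every $f\in U^\ell$.

Each round reads the old edges in a fresh uniform order. So, by induction, the law of $(y_i,\beta,\mathcal N,e_1,\dots,e_s)$ is invariant under permutations of these edges. For the same reason, the edges not read in round $i$ are exchangeable given $y_{i+1}$ and $s_i$. Write $e^{(i)}=e_{\pi_i(s)}$ for one of them.

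*Candidate $i$* adds a batch $A$ of $b_i/\alpha$ proposals, each accepted with probability $\alpha w_i(f)$, and replaces $s$ by $s-b_i$. For small $\theta$ we have $b_i\le t$, so this is a state. In Sections 4.3 and 4.4 we fix $i$ and omit it from $b,w,\widehat w,V,y,\pi$. We write $P$ for the pins of round $i$.

### 4.3. The cost of the new batch

Given $(\beta,y)$, the batch is independent of all earlier variables. By (7) and (12), for any collection $V'$ of earlier variables that includes $\beta$,
$$D(A\mid V')\le D(A\mid\beta,y)\le b\big(\mathbb E\langle\varphi(w)\rangle_\beta+\varepsilon\big)\le C_0b.\tag{15}$$
In particular, $I(y;A\mid V,P)\le C_0b$.

We need a sharper bound when only $V$ is known. Put $w^A(f)=\mathbb E[w(f)\mid V,P,A]$, and let $A_*$ be one more proposal, with its bit, drawn by the same rule. Expand $D(A\mid V)$ by the chain rule. The entries of $(A,A_*)$ are exchangeable, and conditioning increases $D$. Hence
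$$D(A\mid V)\le\frac b\alpha D(A_*\mid V,P,A)\le b\big(\mathbb E\langle\varphi(w^A)\rangle_\beta+\varepsilon\big).$$

Apply (3) with $r=Q_2b$. Since $j_0\le j\le j+\ell r\le Qj_0$, condition (14) bounds its right side by $(\ell+1)\varepsilon'+o(1)$.

If the sites of $f$ are distinct, then given $(V,P)$, the value $\widehat w(f)$ is an average of $K$ independent variables with mean $\int\omega_i\,d\bigotimes_{u\in f}\mu_u$. Tuples with a repeated site have $\nu_\beta$-measure $O(1/n)$. So Pinsker's inequality gives
$$\mathbb E\langle|w^A-\widehat w|\rangle_\beta\le\Lambda\big(\sqrt{(\ell+1)\varepsilon'}+K^{-1/2}\big)+o(1).$$

The function $x\mapsto w^A\log x-x+1$ is $C_0$-Lipschitz on $[\delta,\Lambda]$, and equals $\varphi(w^A)$ at $x=w^A$. Also $\mathbb E\langle w^A\log\widehat w\rangle_\beta=\mathbb E\langle w\log\widehat w\rangle_\beta$, because the posterior samples are independent of $(y,A)$ given $(V,P)$. With (13), we conclude that
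$$D(A\mid V)\le b\big(\mathbb E\langle w\log\widehat w-\widehat w+1\rangle_\beta+2\varepsilon+o(1)\big).\tag{16}$$

### 4.4. The change in the first term of the potential

Put
$$C(x)=D(A\mid\beta,\mathcal N,e_{\le x}),\qquad G(x)=\min\{D_{\rm vis}(x+b)-D_{\rm vis}(x),\ C_0b\}.$$
By (7), the first term of $\Psi$ increases by at most the average of $C(x)-G(x)$ over $s-b-2t<x\le s-b-t$. Both functions take values in $[0,C_0b]$. Shifting the window to $(s-2t,s-t]$ therefore costs at most $2C_0b^2/t$, which is at most $\varepsilon b$ for small $\theta$. On the shifted window, exchangeability shows that the average of $C$ is $D(A\mid V)$.

Condition on $s_i=x$. By exchangeability,
$$D_{\rm vis}(x+b)-D_{\rm vis}(x)=D(e_{\pi(x+1)},\dots,e_{\pi(x+b)}\mid V).$$
Conditioning also on $P$ raises the right side by at most $2j_0\log k\le\varepsilon b$, since only the pinned values carry information. Conditioning further on the posterior samples does not change it. Now (8) with $\psi=\log\widehat w$ gives
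$$G(x)\ge b\Big(\mathbb E\big[\log\widehat w(e^{(i)})+\langle1-\widehat w\rangle\ \big|\ s_i=x\big]-\varepsilon\Big).$$
The truncation in $G$ is harmless, because the right side is at most $C_0b$.

Combine this with (16), and use Proposition 5 to replace $\langle\cdot\rangle_\beta$ by $\langle\cdot\rangle$. The first term of $\Psi$ increases by at most
$$b\big(\mathbb E\langle w\log\widehat w\rangle-\mathbb E\log\widehat w(e^{(i)})+4\varepsilon+o(1)\big).$$

The energy $\mathcal E$ changes by $b\big(\mathbb E\langle wJ(\sigma(\cdot))\rangle_\beta-\mathbb EJ(\sigma(e^{(i)}))\big)$, and (15) bounds the contribution of $A$ to $D_{\rm hid}$. Let $\Psi_i$ be the potential of candidate $i$. Using Proposition 5 again,
$$\frac{\Psi_i-\Psi}{b_i}\le\mathbb E\langle w_ig_i+\lambda\varphi(w_i)\rangle-\mathbb Eg_i(e^{(i)})-\lambda\,\frac{D_{\rm hid}(s)-D_{\rm hid}(s-b_i)}{b_i}+5\varepsilon+o(1).\tag{17}$$

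### 4.5. Edges left out of every round

Put
$$L_i=\{\pi_i(x):s-t<x\le s\},\qquad L=\bigcap_{i=1}^RL_i,\qquad p=(t/s)^R.$$
For large $n$ we have $p\ge(\gamma/2c)^R$. Moreover $\mathbb E|L|=ps$ and $\operatorname{Var}|L|=O(N)$. For a function $g$ on tuples, write
$$[g]=\frac1{ps}\sum_{x\in L}g(e_x).$$
Realize the posterior samples using independent uniform seeds. Let $\xi_i$ denote all the fresh randomness of round $i$: the variables $\pi_i$ and $s_i$, the number and locations of the pins, and the seeds.

**Claim A.** For small $\theta$, we have $\big|\mathbb E[g_i]-\mathbb Eg_i(e^{(i)})\big|\le\varepsilon$.

Let $S=\bigcap_{i'<i}L_{i'}$, with $S=[s]$ if $i=1$. Averaging over the later rounds gives
$$\mathbb E[g_i]=\frac{(t/s)^{R-i}}{ps}\,\mathbb E\sum_{x\in L_i}g_i(e_x)\mathbf 1_{x\in S}.$$
Condition on the state and on $\xi_i$. The set $S$ is independent of these. The vector $(g_i(e_x))_{x\in L_i}$ depends on the earlier rounds only through the values pinned in round $i$. It therefore belongs to a fixed family of at most $k^{2j_0}$ vectors, all with entries bounded by $C_0$.

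For each fixed vector $v$ in this family, Azuma's inequality for random permutations shows that $\sum_xv_x(\mathbf 1_{x\in S}-(t/s)^{i-1})$ is subgaussian with variance proxy $O(N)$. The expected maximum of its absolute value over the family is $O(\sqrt{Nj_0\log k})=O(\sqrt\theta N)$.

We may thus replace $\mathbf 1_{x\in S}$ by $(t/s)^{i-1}$, changing $\mathbb E[g_i]$ by $O(\sqrt\theta)$. What remains is $t^{-1}\mathbb E\sum_{x\in L_i}g_i(e_x)=\mathbb Eg_i(e^{(i)})$. This proves Claim A.

**Claim B.** For small $\theta$ and every $i$,
$$\lambda\,\frac{D_{\rm hid}(s)-D_{\rm hid}(s-b_i)}{b_i}\ge-\mathbb E[\bar g]+\lambda\,\mathbb E\langle1-e^{-\bar g/\lambda}\rangle-o(1).$$

Take $\theta$ so small that $b_i\le ps/2$. Then $|L|\ge b_i$ with probability $1-o(1)$. Fix values of $\xi_1,\dots,\xi_R$ for which this holds, and a subset $S\subseteq L$ of size $b_i$. These choices are independent of the state, so by exchangeability
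$$D_{\rm hid}(s)-D_{\rm hid}(s-b_i)=D\big((e_x)_{x\in S}\ \big|\ \sigma,\beta,\mathcal N,(e_x)_{x\in[s]\setminus S}\big).$$
No round reads an edge indexed by $L$. Hence $\bar g$ is a function of the conditioning variables. Apply (8) with $\psi=-\bar g/\lambda$, then average over $S$ and over the $\xi$'s. Since $\bar g$ is bounded and $|L|/(ps)\to1$ in $L^1$, Claim B follows.

**Proof of Proposition 6.** Insert both claims into (17) and average over $i$. The terms $\mathbb E[g_i]$ cancel against $\mathbb E[\bar g]$, leaving
$$\frac1R\sum_i\frac{\Psi_i-\Psi}{b_i}\le\mathbb E\Big\langle\frac1R\sum_i\big(w_ig_i+\lambda\varphi(w_i)\big)-\lambda(1-e^{-\bar g/\lambda})\Big\rangle+6\varepsilon+o(1).$$
By (11), the right side is at most $8\varepsilon+o(1)<\eta$. So some candidate satisfies $\Psi_i\le\Psi+\eta b_i$. ∎

## 5. Proof of Theorem 3

Take $\eta=\lambda^2$. In this section, constants in $O(\cdot)$ depend only on the model.

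Start with $s=m$ and no proposals. This is a state with $D_{\rm vis}=0$ and $\Psi=\lambda S_0$, where
$$S_0=I(\sigma;e_{\le m})+\mathbb E\sum_{x\le m}J(\sigma(e_x))=O(N).$$
Since $\sigma$ is a Gibbs sample,
$$NF_N=H(\sigma)+N\,\mathbb E\Gamma(p_\sigma)-S_0.\tag{18}$$

Apply Proposition 6 until $s<3t$. This takes at most $c/\theta$ steps. To prove (1) we may pass to subsequences, so we may assume that the number of steps does not depend on $n$. The final state has $(m-s)/\alpha$ proposals and potential at most $\lambda S_0+c\lambda^2N$. Every term of the potential is nonnegative, so
$$D(\mathcal N\mid\beta)=O(\lambda N),\qquad D(\mathcal N\mid\beta,\sigma)+\mathbb E\sum_{f\text{ accepted}}J(\sigma(f))\le S_0+c\lambda N.\tag{19}$$

Each block, with its accepted proposals as edges, is a system on $n$ vertices. Let $Y$ be the sum of the logarithms of their partition functions. Apply the Gibbs variational principle to the law of $\sigma$ given $(\beta,\mathcal N)$:
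$$\mathbb EY\ge H(\sigma\mid\beta,\mathcal N)+n\sum_{i=1}^M\mathbb E\Gamma(p_{\sigma|\beta^{-1}(i)})-\mathbb E\sum_{f\text{ accepted}}J(\sigma(f)).$$
Because $\beta$ is independent of $\sigma$, the middle term is $N\mathbb E\Gamma(p_\sigma)+o(N)$. For the same reason, (7) shows that the first term is at least $H(\sigma)-D(\mathcal N\mid\beta,\sigma)$. By (18) and (19),
$$\mathbb EY\ge NF_N-c\lambda N-o(N).\tag{20}$$

It remains to make the acceptance bits independent. Let $p_i$ be the conditional probability that bit $i$ equals 1, given $\beta$, all proposals and the earlier bits. Relative entropy dominates squared Hellinger distance, so
$$\sum_i\mathbb E(\sqrt{p_i}-\sqrt\alpha)^2\le D(\mathcal N\mid\beta)=O(\lambda N).$$
Couple the bits sequentially with independent Bernoulli$(\alpha)$ bits. We have
$$|p_i-\alpha|\le(\sqrt{p_i}-\sqrt\alpha)^2+2\sqrt\alpha\,|\sqrt{p_i}-\sqrt\alpha|,$$
and there are at most $cN/\alpha$ bits. By Cauchy–Schwarz, the expected number of disagreements is $O(\sqrt\lambda N)$, uniformly in $\alpha$. Each disagreement changes $Y$ by at most $\|J\|_\infty$.

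With independent bits, each block has a binomial number of independent uniform edges, with mean $(m-s)/M=cn-O(\gamma n)$. Therefore
$$\mathbb EY\le N\big(F_n+O(\gamma+\sqrt\lambda)+o(1)\big).$$
Comparing with (20) and letting $\gamma,\lambda\to0$ proves (1). ∎

## 6. Proof of Theorem 1

By uniform approximation, we may assume that $\Gamma$ is Lipschitz. We may also assume $r\ge1$.

### 6.1. Local observables on marked graphs

Fix $c>0$ and a finite set $T_0$. Let $\mathbb G_n$ have $m=\lfloor cn\rfloor$ independent edges, each a uniform ordered pair of elements of $[n]\times T_0$. Regard it as an oriented multigraph on $[n]$ with marked edge ends. Local observables may now depend on orientations and marks.

**Lemma 7.** $\mathbb E\Phi(\mathbb G_n)$ converges.

*Proof.* We let each vertex declare its coloured neighbourhood, and penalize false declarations.

Fix a large integer $\Delta$, and give each edge end an independent uniform *port* in $[2^\Delta]$. Delete every edge that has an end at a vertex of degree greater than $\Delta$, or an end sharing both its vertex and its port with another end. Call the result $\mathbb G^\circ$, and let $X$ be the number of deleted edges. Then $\mathbb EX=O(2^{-\Delta}n)$.

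Define *views*, as in [YK], recursively. A view of depth 0 is a colour. A view of depth $i+1$ is a colour together with at most $\Delta$ occupied ports. Each occupied port carries an edge description (orientation, both marks and the far port) and a view of depth $i$.

Let $\mathcal V$ be the set of views of depth $r$, so that $\log|\mathcal V|\le\Delta^{O(1)}$. A colouring $\sigma$ of $\mathbb G^\circ$ determines true views $\tau^\sigma\in\mathcal V^n$. The true view of a vertex determines its $r$-ball whenever that ball is a tree. Define $\Theta$ on $\mathcal V$ accordingly, and arbitrarily on views that do not come from trees. Composing with $\Gamma$ gives a function $\widetilde\Gamma$ of laws on $\mathcal V$. Changing one coordinate of $\tau\in\mathcal V^n$ changes $n\widetilde\Gamma(p_\tau)$ by at most a constant $C$ independent of $\Delta$.

An edge of $\mathbb G_n$ is *consistent* with $\tau$ if, at each of its ends, the declared view has the corresponding port occupied, with the correct edge description and with the depth $r-1$ truncation of the view declared at the other end. Let $\mathrm{Inc}(\tau)$ count inconsistent edges, and let $\deg\tau_v$ count the occupied ports of $v$. Put
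$$\mathrm{Pen}(\tau)=\sum_v\deg\tau_v-2m+3\,\mathrm{Inc}(\tau).$$
True views satisfy $\mathrm{Pen}(\tau^\sigma)\le X$.

For general $\tau$, at least $m-X-\mathrm{Inc}$ edges of $\mathbb G^\circ$ are consistent, and their ends use distinct occupied ports. If $\mathrm{Un}$ is the number of remaining occupied ports, it follows that
$$\mathrm{Inc}+\mathrm{Un}\le\mathrm{Pen}+2X.$$
Call a vertex good if it has no such remaining port and meets no inconsistent edge. At most $2(\mathrm{Pen}+2X)$ vertices are not good.

Let $\sigma$ consist of the root colours of $\tau$. By induction on depth, $\tau_v=\tau_v^\sigma$ whenever all vertices within distance $r$ of $v$ in $\mathbb G^\circ$ are good. With $\Delta_1=2(\Delta+1)^r$, we get
$$d(\tau,\tau^\sigma)\le\Delta_1(\mathrm{Pen}(\tau)+2X).\tag{21}$$

Put $\Lambda=\Delta_1(C+\log|\mathcal V|+\Delta)\le\Delta^{O(1)}$, and define
$$\widetilde Z=\sum_{\tau\in\mathcal V^n}e^{n\widetilde\Gamma(p_\tau)-\Lambda\mathrm{Pen}(\tau)},\qquad Z^\circ=\sum_{\sigma\in[q]^n}e^{n\widetilde\Gamma(p_{\tau^\sigma})}.$$
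Keeping only true views gives a lower bound on $\widetilde Z$, and (21) gives an upper bound:
$$e^{-\Lambda X}Z^\circ\le\widetilde Z\le e^{2\Lambda X}\big(1+|\mathcal V|e^{C-\Lambda/\Delta_1}\big)^nZ^\circ=e^{2\Lambda X}(1+e^{-\Delta})^nZ^\circ.$$

The $r$-balls of $\mathbb G_n$ and $\mathbb G^\circ$ agree at all but $\Delta_1X$ vertices. The expected number of $r$-balls of $\mathbb G^\circ$ containing a cycle is $o(n)$. Hence
$$\limsup_n\Big|\mathbb E\Phi(\mathbb G_n)-\frac1n\mathbb E\log\widetilde Z\Big|\le\Delta^{O(1)}2^{-\Delta}.$$

Apart from the factor $e^{2\Lambda m}$, the sum $\widetilde Z$ is a partition function covered by Theorem 3, with colour set $\mathcal V$, $\ell=2$ and $T=T_0\times[2^\Delta]$. So $\frac1n\mathbb E\log\widetilde Z$ converges. Let $\Delta\to\infty$. ∎

We also use the following standard consequence of Azuma's inequality; see [W] for the configuration model. If a graph function changes by $O(1)$ when one edge is added or deleted, then it lies within $\varepsilon n$ of its mean with probability $1-e^{-\Omega(n)}$. This holds in $G(n,c/n)$ and in the $d$-regular configuration model.

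### 6.2. Erdős–Rényi graphs

Modify $\Theta$ to take a fixed value whenever some vertex within distance $r$ of the root has degree greater than $\Delta$. This is a local observable of radius $r+1$. Let $\Phi_\Delta$ be the resulting functional, and $N_\Delta$ the number of roots within distance $r$ of such a vertex.

Both $n\Phi_\Delta$ and $N_\Delta$ change by $O_\Delta(1)$ when one edge changes. Moreover, $G(n,c/n)$ can be coupled with $\lfloor cn/2\rfloor$ independent uniform edges so that $o(n)$ edges differ on average. By Lemma 7, concentration and Borel–Cantelli, $\Phi_\Delta(G_n)$ converges almost surely to a constant.

Finally, $|\Phi-\Phi_\Delta|=O(N_\Delta/n)$. Concentration and local convergence to the Poisson Galton–Watson tree show that $\limsup_nN_\Delta/n$ tends to 0 almost surely as $\Delta\to\infty$. This proves Theorem 1 for $G(n,c/n)$.

### 6.3. Regular graphs

Fix an integer $S$, and take $\mathbb G_n$ with $T_0=[d]\times[S]$ and $Sdn/2$ edges. An end $(v,i,\cdot)$ uses the half-edge $(v,i)$. The *round* of an edge is the last coordinate of its first end.

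Build a matching of the $dn$ half-edges in rounds $1,\dots,S$. In each round, select every edge of that round whose two half-edges are distinct, still unmatched, and used by no other edge of that round.

If a fraction $x$ of the half-edges is unmatched before a round, the expected fraction matched in that round is $e^{-2}x^2+o(1)$. By Jensen's inequality, the expected unmatched fractions satisfy $x_{i+1}\le x_i-e^{-2}x_i^2+o(1)$. Thus $x_S\le e^2/S+o(1)$.

Let $G_n^S$ be the multigraph of selected edges. Its $r$-balls are determined by the marked $(r+S)$-balls of $\mathbb G_n$, so $\mathbb E\Phi(G^S_n)$ converges by Lemma 7.

The law of the matching is invariant under all permutations of the half-edges. Completing it uniformly therefore gives the configuration model $G_n^*$. On multigraphs of maximum degree $d$, one edge changes $n\Phi$ by $O(1)$. Hence
$$|\mathbb E\Phi(G_n^*)-\mathbb E\Phi(G_n^S)|\le O(1/S)+o(1),$$
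and $\mathbb E\Phi(G_n^*)$ converges.

The probability that $G_n^*$ is simple is bounded away from zero, and conditionally on this event it is uniform [W]. Exponential concentration and Borel–Cantelli finish the proof. ∎

## 7. Proof of Corollary 2

Apply Theorem 1 to $L\Gamma$ and divide by $L$. The result differs from $\max_\sigma\Gamma(\mu^\Theta(G_n,\sigma))$ by at most $(\log q)/L$. Letting $L\to\infty$ shows that
$$\max_\sigma\Gamma(\mu^\Theta(G_n,\sigma))\ \text{ converges almost surely to a constant.}\tag{22}$$

**Part 2.** Let $\mathcal Q_n=\{\mu^\Theta(G_n,\sigma):\sigma\in[q]^n\}$. Apply (22) to $\Gamma=-\|\cdot-\mu\|_{\rm TV}$ for a countable dense set of laws $\mu$. The functions $\mathrm{dist}(\cdot,\mathcal Q_n)$ are 1-Lipschitz on a compact simplex, so they converge uniformly to a deterministic function. This is Hausdorff convergence of $\mathcal Q_n$.

For regular graphs there are finitely many coloured $r$-balls, and we let $\Theta$ distinguish all of them. For $G(n,c/n)$, finitely many uncoloured ball types almost surely account, in the limit, for all but an $\varepsilon$-fraction of the vertices. Let $\Theta$ distinguish the colourings of these types and merge all other balls. Then let $\varepsilon\to0$.

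**Part 3.** The logarithm of the weight of $\sigma$ is a sum over vertices of a function of the coloured 1-ball. For regular graphs, Theorem 1 applies directly with a linear $\Gamma$. For $G(n,c/n)$, first drop the terms from vertices of degree greater than $\Delta$. The edge density and the degree frequencies converge almost surely, so the limiting error tends to zero as $\Delta\to\infty$.

**Part 1.** Any set of more than $n/2$ vertices contains a vertex whose degree is at most twice the average degree. Move such vertices one at a time out of the larger side of a cut. For a constant $\Lambda$ greater than twice the limiting average degree, this shows that almost surely, for large $n$,
$$\mathrm{bw}(G_n)=\min_{S\subseteq[n]}\Big(e(S,S^c)+\Lambda\big||S|-n/2\big|\Big)+O(1).$$
Now apply (22) with $q=2$, truncating degrees as in Part 3.

**Part 4.** Let $h_\varepsilon(G_n)$ be the minimum of $e(S,S^c)/|S|$ over $\varepsilon n\le|S|\le n/2$. It converges by Part 2, since $|S|$ can be adjusted at a cost of $d$ cut edges per vertex.

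For every $\delta>0$ there is $\varepsilon>0$ such that, with high probability, every nonempty set of at most $\varepsilon n$ vertices has ratio at least $d-2-\delta$ [HLW, §4.6]. With high probability $G_n$ is also connected, and a connected set of $\lceil\varepsilon n\rceil$ vertices gives $h_\varepsilon\le d-2+o(1)$. So the Cheeger constant lies between $h_\varepsilon-\delta-o(1)$ and $h_\varepsilon$. Let $\delta\to0$. ∎

## References

- [Au] T. Austin, Measure concentration and the weak Pinsker property, *Publ. Math. IHÉS* 128 (2018).
- [BCG] C. Borgs, J. Chayes, D. Gamarnik, Convergent sequences of sparse graphs: a large deviations approach, *Random Structures Algorithms* 51 (2017).
- [BG] S. Bobkov, F. Götze, Exponential integrability and transportation cost related to logarithmic Sobolev inequalities, *J. Funct. Anal.* 163 (1999).
- [BGT] M. Bayati, D. Gamarnik, P. Tetali, Combinatorial approach to the interpolation method and scaling limits in sparse random graphs, *Ann. Probab.* 41 (2013).
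- [BR] B. Bollobás, O. Riordan, Sparse graphs: metrics and random models, *Random Structures Algorithms* 39 (2011).
- [CHI] H.-B. Chen, F.-H. Ho, V. Issa, A formula for the free energy of non-convex vector spin glasses, arXiv:2610.18744.
- [CKPZ] A. Coja-Oghlan, F. Krzakala, W. Perkins, L. Zdeborová, Information-theoretic thresholds from the cavity method, *Adv. Math.* 333 (2018).
- [DMS] A. Dembo, A. Montanari, S. Sen, Extremal cuts of sparse random graphs, *Ann. Probab.* 45 (2017).
- [FL] S. Franz, M. Leone, Replica bounds for optimization problems and diluted spin systems, *J. Stat. Phys.* 111 (2003).
- [G1] D. Gamarnik, Right-convergence of sparse random graphs, *Probab. Theory Related Fields* 160 (2014).
- [G2] D. Gamarnik, The satisfiability conjecture for random k-SAT formulas. Human-friendly exposition of the recent OpenAI resolution, arXiv:2611.10139.
- [GT] F. Guerra, F. Toninelli, The thermodynamic limit in mean field spin glass models, *Comm. Math. Phys.* 230 (2002).
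- [H] B. Huang, Convergence of maximum bisection ratio of sparse random graphs, *Electron. Commun. Probab.* 23 (2018).
- [HLS] H. Hatami, L. Lovász, B. Szegedy, Limits of locally–globally convergent graph sequences, *Geom. Funct. Anal.* 24 (2014).
- [HLW] S. Hoory, N. Linial, A. Wigderson, Expander graphs and their applications, *Bull. Amer. Math. Soc.* 43 (2006).
- [LM] L. Lichev, D. Mitsche, On the minimum bisection of random 3-regular graphs, *Electron. J. Combin.* 30(2) (2023), P2.40.
- [Ma] K. Marton, A simple proof of the blowing-up lemma, *IEEE Trans. Inform. Theory* 32 (1986).
- [Mo] A. Montanari, Estimating random variables from random sparse observations, *Eur. Trans. Telecommun.* 19 (2008).
- [O] OpenAI, The Mézard–Parisi formula for diluted spin glasses, preprint (2026).
- [P1] D. Panchenko, The Mézard–Parisi formula, arXiv:2610.39545.
- [P2] D. Panchenko, The Mézard–Parisi formula for diluted Potts models, arXiv:2611.20345.
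- [RT] P. Raghavendra, N. Tan, Approximating CSPs with global cardinality constraints using SDP hierarchies, *SODA* 2012.
- [S] J. Salez, The interpolation method for random graphs with prescribed degrees, *Combin. Probab. Comput.* 25 (2016).
- [TTV] L. Trevisan, M. Tulsiani, S. Vadhan, Regularity, boosting, and efficiently simulating every high-entropy distribution, *CCC* 2009.
- [W] N. Wormald, Models of random regular graphs, in *Surveys in Combinatorics*, 1999.
- [YK] M. Yamashita, T. Kameda, Computing on anonymous networks I, *IEEE Trans. Parallel Distrib. Syst.* 7 (1996).
- [Z] M. Zinkevich, Online convex programming and generalized infinitesimal gradient ascent, *ICML* 2003.
- [ZB] L. Zdeborová, S. Boettcher, A conjecture on the maximum cut and bisection width in random regular graphs, *J. Stat. Mech.* (2010), P02020.
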